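\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,hmargin=30mm,vmargin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture}{Conjecture}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.1em}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\Per}{\operatorname{Per}}

\title{Compact families of Jacobians and covers of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14H10, 14H40; Secondary 14D07, 14G35, 32G15}
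\keywords{Torelli locus, complete subvariety, periods, positive current, monodromy}

\begin{document}
\begin{abstract}
We prove that a compact subvariety of the closed Torelli locus in
$\mathcal A_g$ has dimension at most $g-1$. This was conjectured by
Krichever and was known for $g\le15$. We also show that every family
of genus $g$ curves with $g$ moduli contains a dense set of covers of
any prescribed elliptic curve, and that $g-1$ moduli suffice if the
elliptic curve is not prescribed. These last two bounds are sharp in
every genus.
\end{abstract}
\maketitle

\section{Introduction}

Let $\mathcal M_g$ be the moduli space of smooth complex projective
curves of genus $g\ge2$, and let $\mathcal A_g$ be the moduli space of
principally polarized abelian varieties of dimension $g$. A stable
curve is of \emph{compact type} if each of its nodes separates it.
These curves form a partial compactification $\mathcal M_g^{\rm ct}$
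of $\mathcal M_g$. Taking Jacobians gives a proper map
$\mathcal M_g^{\rm ct}\to\mathcal A_g$, injective on $\mathcal M_g$.
Its image $\mathcal J_g$ is the \emph{closed Torelli locus}. It
consists of the products of Jacobians of smooth curves. All
subvarieties below are algebraic and irreducible.

Diaz proved that a compact subvariety has dimension at most $g-2$ in
$\mathcal M_g$ and at most $2g-3$ in $\mathcal M_g^{\rm ct}$
\cite{Diaz1,Diaz2}. In characteristic $p$ the curves of $p$-rank zero
attain the second bound \cite{FvdG}. Over $\CC$, Keel and Sadun
lowered it to $2g-4$ for $g\ge3$ \cite{KS}. Krichever announced the
bound $\lfloor 3g/2\rfloor-2$, by an argument which has a gap
\cite[\S1.4]{GMST}. For families whose general member is smooth he
proposed a much smaller bound \cite[Conjecture~1.2]{Krichever}.

\begin{conjecture}[Krichever]
A compact subvariety of $\mathcal M_g^{\rm ct}$ which meets
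$\mathcal M_g$ has dimension at most $g-1$.
\end{conjecture}

Grushevsky, Mondello, Salvati Manni and Tsimerman proved the bound
$g-1$ for compact subvarieties of $\mathcal A_g$ which are Hodge
generic, that is, contained in no proper special subvariety. They
also proved it for all compact subvarieties when $g\le15$
\cite[Theorems~A and~B]{GMST}. This settles the conjecture for
$g\le15$, and they restate it for $\mathcal J_g$ in every genus
\cite[Corollary~C and \S1.4]{GMST}. For large $g$, however,
$\mathcal A_g$ contains compact Shimura varieties of dimension about
$g^2/16$. A proof must therefore use a property of Jacobians.

\begin{theorem}\label{thm:compact}
For every $g\ge2$, a compact subvariety of $\mathcal J_g$ has
dimension at most $g-1$. In particular, Krichever's conjecture holds.
\end{theorem}

Thus every family of smooth curves with $g$ moduli degenerates to a
curve with a nonseparating node. Also, a compact Shimura subvariety of
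$\mathcal A_g$ meets $\mathcal J_g$ in dimension at most $g-1$.

\subsection{Covers of elliptic curves}

Our second result requires no compactness. We say that a curve
\emph{covers} an elliptic curve $E$ if it has a nonconstant map to
$E$. Density refers to the complex topology.

\begin{theorem}\label{thm:density}
Let $Z\subset\mathcal M_g$ be a locally closed subvariety.
\begin{enumerate}
\item If $\dim Z\ge g-1$, the curves which cover some elliptic curve
are dense in $Z$.
\item If $\dim Z\ge g$, then for every elliptic curve $E$ the curves
which cover $E$ are dense in $Z$.
\end{enumerate}
For no $g$ can either bound be lowered.
\end{theorem}

Colombo and Pirola obtained the first results of this kind, for
$\mathcal M_g$ and for subvarieties of small codimension \cite{CP}.
For Hodge generic $Z$, density follows from the work of Eterovi\'c
and Scanlon \cite{ES} and of Khelifa and Urbanik \cite{KU}.
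Theorem~\ref{thm:density} removes the genericity assumption. This
cannot be done in $\mathcal A_g$, where the compact Shimura varieties
mentioned above violate~(ii).

\subsection{Fixed periods and the number of moduli}

Our starting point is Wan's work on Goldman's ergodicity conjecture
\cite{Wan}. Wan studies the families of branched hyperbolic structures
with fixed holonomy. Integrating them against an invariant measure on
the space of holonomies gives a positive closed current on moduli
space. The vanishing of a tautological class forces this current to
be zero, so the holonomies in question form a null set.

We apply this scheme to holomorphic one-forms. Such a form is a
branched Euclidean structure, and its holonomy is its cohomology
class. Over a compact base the current represents the top Chern class
of the Hodge bundle, which vanishes. Hence almost no class is
realized by a holomorphic form (Section~\ref{sec:current}). To obtain
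a contradiction we must show that a family with $g$ moduli realizes
many classes. The main new ingredient is a bound on the dimension of
a family with fixed holonomy. Write $\mathcal T_g$ for the
Teichm\"uller space of a closed surface $\Sigma$ of genus $g$.

\begin{theorem}\label{thm:leaf}
Let $\Lambda\subset\mathcal T_g$ be a connected locally closed complex
submanifold. Let $S\subset H^1(\Sigma;\CC)$ be a subspace of dimension
$s\ge2$ which consists of classes of holomorphic forms on every curve
of $\Lambda$. Suppose that on no such curve is $S$ pulled back along a
map of degree at least two to another curve. Then
$\dim\Lambda\le g-s$.
\end{theorem}

For $s=2$ this is the familiar count of $g-2$ moduli for curves on an
abelian surface. It matters here that $S\oplus\overline S$ need not be
defined over $\Q$. We apply the theorem to real summands of the
cohomology of a family with many moduli, and find a rational summand
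all of whose real parts vary substantially. Satake's classification
and the Hasse principle then identify its monodromy group and show
that it is isotropic (Section~\ref{sec:monodromy}). The Ax--Schanuel
theorem supplies the required classes (Section~\ref{sec:realization}).
These last three tools, and the passage to an elliptic factor, are
used in a similar way in \cite{GMST}.

\section{The volume form on the space of periods}\label{sec:current}

Let $Z$ be a smooth connected quasi-projective variety with universal
cover $\widetilde Z$. By a \emph{variation} on $Z$ we mean a polarized
variation of rational Hodge structure of type $(1,0),(0,1)$ whose
monodromy preserves a lattice. We denote it by its space $V\ne0$ of
flat rational sections on $\widetilde Z$, and write $\psi$ for the
polarization and $2h=\dim V$. A point $z\in\widetilde Z$ determines a
complex structure $J_z$ on $V_\R$ with $i$-eigenspace $V_z^{1,0}$. It
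is \emph{compatible} with $\psi$, meaning that it preserves $\psi$ and
that $\psi(x,J_zx)>0$ for $x\ne0$. The compatible complex structures
form the Siegel space of $V$. The set of realized classes is the cone
\[
 \Per(V)=\bigcup_{z\in\widetilde Z}V_z^{1,0}\subset V_\CC .
\]

\subsection{The current of a compact family}

The next proof is the construction of \cite[\S4]{Wan} for abelian
holonomy. The resulting vanishing is equivalent to the pointwise
vanishing of the top Chern form exploited by Keel and Sadun \cite{KS}.

\begin{proposition}\label{prop:current}
If $Z$ is projective, then $\Per(V)$ has Lebesgue measure zero in
$V_\CC$.
\end{proposition}

\begin{proof}
The Hermitian form $Q(\omega)=-i\psi(\omega,\bar\omega)$ is
nondegenerate, and is positive on each $V_z^{1,0}$. Let
$\mathcal X\subset\PP(V_\CC)$ be the connected open set of positive
lines. Let $\Omega$ be the Chern form of the tautological line bundle
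on $\mathcal X$ for the metric $Q$. At $[\omega]$ it is a nonzero
multiple of the form associated with $Q|_{\omega^\perp}$, so it is
nondegenerate. For a suitable sign, $\pm\Omega^{2h-1}$ is therefore a
positive volume form, invariant under monodromy.

Let $\mathbb E$ be the Hodge bundle, with fibers $V_z^{1,0}$, and let
$\pi:P\to Z$ be its bundle of lines. Over $\widetilde Z$ we have the
holomorphic map $\Phi(z,[\omega])=[\omega]$ to $\mathcal X$. The form
$\Xi=\pm\Phi^*\Omega^{2h-1}$ is closed and strongly positive, and it
descends to $P$. Fiber integration gives a positive closed current
$T=\pi_*\Xi$ of bidegree $(h,h)$ on $Z$.

Up to sign, $T$ represents the Segre class of $\mathbb E$ of degree
$h$. The flat bundle $V_\CC$ is an extension of $\mathbb E^*$ by
$\mathbb E$, so $c(\mathbb E)c(\mathbb E^*)=1$ in real cohomology.
Thus $[T]=\pm c_h(\mathbb E)$. This is, up to sign, the Euler class of
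the flat bundle $V_\R$. It vanishes in real cohomology because the
monodromy preserves a lattice \cite{Sullivan}. Hence $T$ is exact.

Suppose that $\Phi$ is a submersion at some point, and put $k=\dim Z$.
The kernel of $d\Phi$ there has dimension $k-h\ge0$. It injects into
the tangent space of $Z$, since $\Phi$ embeds each fiber of $\pi$. For
a K\"ahler form $\alpha$ on $Z$, the top-degree form
$\Xi\wedge\pi^*\alpha^{k-h}$ is then positive at this point and
nonnegative everywhere. So $\int_ZT\wedge\alpha^{k-h}>0$, contrary to
Stokes' theorem. Every point is therefore critical for $\Phi$, and
Sard's theorem finishes the proof.
\end{proof}

\subsection{Rational planes}

\begin{corollary}\label{cor:plane}
If $Z$ is projective and $\Pi\subset V$ is a rational plane, then
$\Per(V)\cap\Pi_\CC$ has measure zero in $\Pi_\CC$.
\end{corollary}

\begin{proof}
Let $\Lambda\subset\widetilde Z$ be the closed analytic set where
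$\Pi_\CC\cap V_z^{1,0}\ne0$. We may assume it is nonempty. For
$z\in\Lambda$ the plane $\Pi_\R$ is $J_z$-stable. If $e,f$ is a basis
of $\Pi$, the Hodge norm of $v=e\wedge f$ therefore has the constant
value $|\psi(e,f)|$ on $\Lambda$.

Let $\Gamma_v\subset\pi_1(Z)$ be the stabilizer of $v$. The orbit of
$v$ lies in a lattice of $\bigwedge^2V$, and the Hodge norms at the
points of a compact set $K\subset\widetilde Z$ are uniformly
comparable. So $\gamma\Lambda$ meets $K$ for only finitely many cosets
$\gamma\Gamma_v$. It follows that $\Gamma_v\backslash\Lambda\to Z$ is
finite, and that $\Gamma_v\backslash\Lambda$ is projective. On a
resolution of each of its components, $\Pi$ defines a variation of
rank two. Countably many translates of their sets of realized classes
cover $\Per(V)\cap\Pi_\CC$. Apply Proposition~\ref{prop:current}.
\end{proof}

\section{Families of curves with fixed periods}\label{sec:leaf}

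We now prove Theorem~\ref{thm:leaf}. We may take $\Lambda$ to be a
small ball of positive dimension. Let $\mathcal C\to\Lambda$ be the
universal curve. A basis of $S$ gives holomorphic forms
$\omega_1,\dots,\omega_s$ on the fibers. Integrating them from a
holomorphic section gives a multivalued holomorphic map
$x:\mathcal C\to S^*=\CC^s$. Its branches differ by constants, because
the periods are fixed. Thus $dx$ is a single-valued holomorphic
one-form on the total space $\mathcal C$.

\subsection{The normal section}

Fix a fiber $C=C_z$. After removing the common zeros of the
$\omega_j$, we regard $S$ as a base point free space of sections of a
line bundle $L\subset K_C$. In particular $h^0(L)\le g$. Define a
vector bundle $\cN$ by
\begin{equation}\label{eq:normal}
 0\longrightarrow L^{-1}\longrightarrow S^*\otimes\cO_C
  \longrightarrow\cN\longrightarrow0 .
\end{equation}
Given $\xi\in T_z\Lambda$, choose local holomorphic lifts $\tilde\xi$
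of $\xi$ along $C$. Two lifts differ by a vector field tangent to $C$,
which $dx$ maps into $L^{-1}$. So the local functions $dx(\tilde\xi)$
define a section $n(\xi)\in H^0(C,\cN)$. The following lemma is a
variant of an observation of Arbarello and Cornalba \cite{AC}.

\begin{lemma}\label{lem:injective}
For $z$ in a nonempty open subset of $\Lambda$, the map
$n:T_z\Lambda\to H^0(C_z,\cN)/S^*$ is injective.
\end{lemma}

\begin{proof}
Take coordinates $(z,w)$ on $\mathcal C$ near a point where
$\partial_wx\ne0$. By the identity theorem, $n(\xi)$ is the image of
$c\in S^*$ exactly when
\[
 (\partial_\xi x-c)\wedge\partial_wx=0\qquad\text{for all }w.
\]
These are linear equations in $(\xi,c)$ with coefficients holomorphic
in $z$. On the open set where their rank is maximal, the solutions
form a holomorphic vector bundle. Suppose it is nonzero, and take a
nowhere zero local section $(\xi,c)$. Since $s\ge2$ and the $\omega_j$
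are independent, the vectors $\partial_wx$ do not all lie on one line.
Hence $\xi$ is nowhere zero.

Restrict the family to an integral curve of $\xi$ with parameter $t$,
and replace $x$ by $x-\int c\,dt$. Then
$\partial_tx=a(t,w)\partial_wx$ with $a$ holomorphic. The flow of
$\partial_t-a\partial_w$ preserves $x$. For small $t$ it identifies a
disk in $C_0$ with a disk in $C_t$, matching all the forms $\omega_j$.

On either curve, consider the field generated over $\CC$ by the
functions $\omega_j/\omega_1$ and their iterated images under the
derivation $\delta u=du/\omega_1$. It contains a nonconstant function
$u$, so it is the function field of a quotient curve. The form
$\omega_1=du/\delta u$, and hence each $\omega_j$, is pulled back from
this quotient. By hypothesis the quotient map has degree one. The
identification of disks matches the generators of the two fields, so
it induces an isomorphism $\CC(C_0)\cong\CC(C_t)$. The integral curve
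thus lies in one orbit of the mapping class group. This is impossible,
since the orbit is countable.
\end{proof}

\subsection{Counting normal sections}

\begin{proof}[Proof of Theorem~\ref{thm:leaf}]
The pairs $(z,\varphi)$, with $\varphi:C_z\to\PP^1$ holomorphic, form
an analytic space over $\Lambda$ which is a countable union of complex
manifolds. By Sard's theorem we may choose $z$ as in
Lemma~\ref{lem:injective} so that it is a regular value of the
projection from each of these manifolds. Then every map from $C=C_z$
to $\PP^1$ extends holomorphically to the nearby fibers.

Let $Y$ be the normalization of the image of $C$ under the linear
system $S$, and let $\varphi:C\to Y$ be the induced map. Its degree
may exceed one. The sequence \eqref{eq:normal} is the pullback of the
analogous sequence on $Y$, with terms $L_Y^{-1}$ and $\cN_Y$.

\smallskip
\emph{Suppose that $Y$ has positive genus.} Then $s\ge3$. We use a
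filtration due to Lazarsfeld \cite[\S1.4]{Lazarsfeld}. Choose general
points $y_1,\dots,y_{s-2}\in Y$. By the general position theorem
\cite[Ch.~III, \S1]{ACGH}, the sections in $S$ vanishing at these
points form a pencil $S_0$ whose base divisor is exactly $\sum y_j$.
Restriction from $S^*$ to $S_0^*$ induces a surjection
$\cN_Y\to L_Y(-\sum y_j)$. Its kernel has rank and degree $s-2$.
Evaluation at $y_j$, viewed as an element of $S^*$, gives a section of
the kernel which vanishes at $y_j$. These sections are generically
independent. Comparing degrees, we obtain
\[
 0\longrightarrow\bigoplus_j\cO_Y(y_j)\longrightarrow\cN_Y
 \longrightarrow L_Y\Bigl(-\sum_j y_j\Bigr)\longrightarrow0 .
\]
Put $L_j=L(-\varphi^*y_1-\dots-\varphi^*y_j)$ and $L_0=L$. Each $L_j$
has nonzero sections. We claim that
\begin{equation}\label{eq:drop}
 h^0(\varphi^*y_j)+h^0(L_j)\le h^0(L_{j-1}).
\end{equation}
Consider the triples $(y,D_1,D_2)$ with $y\in Y$ general,
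$D_1\in|\varphi^*y|$ and $D_2\in|L_{j-1}(-\varphi^*y)|$. They form a
variety of dimension $h^0(\varphi^*y_j)+h^0(L_j)-1$. The map sending a
triple to $D_1+D_2\in|L_{j-1}|$ has finite fibers. Indeed, a divisor
has finitely many effective subdivisors, and the class of $\varphi^*y$
determines $y$ up to finitely many choices because $Y$ has positive
genus. This proves \eqref{eq:drop}. Pulling the last exact sequence
back to $C$ gives
\[
 h^0(\cN)\le\sum_jh^0(\varphi^*y_j)+h^0(L_{s-2})\le h^0(L)\le g .
\]
Since $S^*$ injects into $H^0(\cN)$, Lemma~\ref{lem:injective} yields
$\dim\Lambda\le g-s$.

\smallskip
\emph{Suppose that $Y=\PP^1$.} We use a trace argument, in the spirit
of Pirola's rigidity theorem for hyperelliptic curves \cite{Pirola}.
Write $\varphi_*\cO_C=\cO\oplus\mathcal E$, where $\mathcal E$ is the
kernel of the trace. Then
\[
 H^0(C,\cN)=H^0(\PP^1,\cN_Y)\oplus H^0(\PP^1,\cN_Y\otimes\mathcal E).
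\]
After shrinking $\Lambda$, extend $\varphi$ to a finite map
$\mathcal C\to\Lambda\times\PP^1$. The trace of $dx$ is a holomorphic
one-form on $\Lambda\times\PP^1$, so it is pulled back from $\Lambda$.
Away from the ramification points, compute $n(\xi)$ with the lifts
which project to $(\xi,0)$. This shows that the trace of $n(\xi)$ is
the image of a constant vector in $S^*$. By
Lemma~\ref{lem:injective},
\[
 \dim\Lambda\le h^0(\cN_Y\otimes\mathcal E).
\]
The bundle $\cN_Y$ is globally generated, so
$\cN_Y=\bigoplus\cO(a_i)$ with $a_i\ge0$ and $\sum a_i=b=\deg L_Y$.
The bundle $\mathcal E$ has no sections, so it is a sum of bundles
$\cO(-m)$ with $m\ge1$. For each such $m$ we have
$\sum_i\max(a_i-m+1,0)\le\max(b-m+1,0)$. Since $s\le b+1$, we conclude
that
\[
 h^0(\cN_Y\otimes\mathcal E)\le h^0(L_Y\otimes\mathcal E)
   =h^0(L)-(b+1)\le g-s .\qedhere
\]
\end{proof}

\section{The monodromy of a family with many moduli}\label{sec:monodromy}

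Let $V$ be a variation on $Z$, and let $M\subset\mathrm{Sp}(V)$ be the
Zariski closure of its monodromy group. Passing to a finite \'etale
cover, we always assume that $M$ is connected and that the monodromy
lies in a neat arithmetic subgroup $\Gamma$ of the identity component
$M(\R)^+$. We use the following standard facts
\cite[\S4.2]{DeligneII}, \cite{Andre}, \cite[\S3]{Moonen}.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The group $M$ is semisimple and has no $\Q$-simple factor with
compact group of real points. The simple factors $M_\sigma$ of $M_\R$
are absolutely simple.
\item Each $\operatorname{ad}J_z$ preserves the Lie algebra of $M_\R$.
All the $J_z$ lie in one $M(\R)^+$-conjugacy class $D$, which is the
product of the Hermitian symmetric domains $D_\sigma$ of the
noncompact factors $M_\sigma$.
\item The induced map $Z\to\Gamma\backslash D$ is algebraic, and its
image lies in no proper weakly special subvariety.
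\end{enumerate}
By (a) and (b), every $J\in D$ can be written as
\begin{equation}\label{eq:J}
 J=J'+\sum_\sigma J_\sigma ,
\end{equation}
where $J'$ commutes with $M$ and $J_\sigma$ is a semisimple element of
the Lie algebra of $M_\sigma$. Here $J_\sigma\ne0$ exactly when
$M_\sigma$ is noncompact. In particular the $M$-isotypic components of
$V$ are subvariations, and those of $V_\R$ are real subvariations. We
call the latter the \emph{real components} of $V$.

For a real subvariation $W$, put $s(W)=\frac12\dim W$, and let $r(W)$
be the generic rank of the holomorphic map $z\mapsto W_z^{1,0}$. We
record two remarks for a variation $V$ which is isotypic over $\Q$.
\begin{enumerate}[label=\textup{(\alph*)},start=4]
\item No real component lies in the real span of a proper rational
subspace of $V$. Indeed, $\operatorname{Aut}(\CC)$ permutes the
isotypic components of $V_\CC$ transitively.
\item If a real component $W$ has $s(W)=1$ and $r(W)=0$, then $M$ is
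trivial and $W=V_\R$. Indeed, the monodromy acts on $W$ by rotations,
so the connected semisimple group $M$ acts trivially on $W$. By (d) it
acts trivially on $V$.
\end{enumerate}

\subsection{A large summand}

Let $\epsilon\in\{0,1\}$. We call a variation $V$
\emph{$\epsilon$-large} if it is isotypic over $\Q$ and
\[
 r(W)\ge s(W)-\epsilon
\]
holds for $W=V_\R$ and for every real component $W$ of $V$.

\begin{proposition}\label{prop:large}
Let $H$ be a variation on $Z$. Suppose that over a dense Zariski open
set it is the first cohomology of a family of smooth curves of genus
$g$ whose map to $\mathcal M_g$ is generically finite onto its image.
If $\dim Z\ge g-\epsilon$, then some isotypic component of $H$ is
$\epsilon$-large.
\end{proposition}

\begin{proof}
Suppose not. For each isotypic component $V_j$ of $H$, choose $W_j$,
equal to $V_{j,\R}$ or to a real component of $V_j$, with
$r(W_j)\le s(W_j)-\epsilon-1$. Put $W=\bigoplus W_j$ and $s=s(W)$.
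Then
\[
 r(W)\le\sum_jr(W_j)\le s-\epsilon-1 .
\]
If $s=1$, then $H$ is isotypic and (e) gives $g=1$. So $s\ge2$.

Choose a small open subset of $\widetilde Z$ which the family embeds
in $\mathcal T_g$ and on which $z\mapsto W_z^{1,0}$ has constant rank.
A connected fiber $\Lambda$ of this map has dimension
\[
 \dim Z-r(W)\ge g-s+1 .
\]
Along $\Lambda$ the space $S=W_z^{1,0}$ is constant. If it were pulled
back along a map $\varphi:C_z\to Y$ of degree at least two, then $W$
would lie in the real span of the proper subspace
$\varphi^*H^1(Y;\Q)$ of $H$. This is excluded by (d). We have reached
a contradiction with Theorem~\ref{thm:leaf}.
\end{proof}

\subsection{The group of a large summand}

From now on $M$ and $D$ refer to the summand $V$ under consideration.
A \emph{constituent} is an irreducible $M$-submodule of $V_\CC$. Put
$B=\operatorname{End}_M(V)$.

\begin{lemma}\label{lem:group}
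Let $V$ be $\epsilon$-large with $M$ nontrivial. Then $B$ commutes
with every $J\in D$, and each irreducible $M$-submodule of $V$ is an
$\epsilon$-large subvariation.

If $V$ is irreducible, then $M$ is almost $\Q$-simple, and each
constituent is the standard representation of a single factor
$M_\sigma$ or its dual. Let $N$ be the dimension of a constituent and
$\mu$ its multiplicity. One of the following holds for all $\sigma$:
\begin{enumerate}
\item $M_\sigma=\mathrm{Sp}(N,\R)$ and $\mu\le2$;
\item $M_\sigma=\mathrm{SO}^*(N)$, $N\ge10$ and $\mu=2$;
\item $M_\sigma=\mathrm{SU}(p_\sigma,q_\sigma)$, where
$p_\sigma+q_\sigma=N\ge4\mu-1$ and $p_\sigma,q_\sigma\ge\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W$ be a real component and $R\subset W_\CC$ a constituent. Write
$R=\bigotimes R_\sigma$, where $R_\sigma$ is an irreducible
representation of the Lie algebra of $M_\sigma$. By largeness and (e)
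we have $r(W)>0$. So $R_\sigma$ is nontrivial for some noncompact
factor $M_\sigma$.

On the isotypic component of $R$, the eigenvalues of $J$ are all the
sums of eigenvalues of the terms of \eqref{eq:J}. A nonzero $J_\sigma$
has at least two eigenvalues on a nontrivial $R_\sigma$, and $J$ has
only two. Hence this noncompact factor $M_\sigma$ is unique, and $J'$
is scalar on the component. It follows that $B$ commutes with $J$.
Thus $V$ is a sum of isomorphic subvariations which are irreducible
under $M$. Passing to one of them preserves the numbers $r$ and does
not increase the numbers $s$. This proves the first assertion.

Now assume that $V$ is irreducible. Put $N=\dim R_\sigma$ and
$\mu=a\dim R/N$, where $a$ is the multiplicity of $R$. These will
agree with the numbers in the statement once we know that
$R=R_\sigma$. With $s=s(W)$, largeness gives
\begin{equation}\label{eq:large}
 \dim D_\sigma\ge r(W)\ge s-1 .
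\end{equation}
We always have $2s\ge\mu N$. Since $W_\CC$ is a symplectic
representation, we have $s\ge N$ if $R_\sigma$ is not symplectic, and
$s\ge\mu N$ if it is not self-dual. By Satake's classification
\cite{Satake}, \cite[\S1.3]{DeligneSh}, the pair $(M_\sigma,R_\sigma)$
occurs, up to isogeny and duality, in the following list.
\[
\begin{array}{llll}
 M_\sigma&R_\sigma&N&\dim D_\sigma\\ \hline
 \mathrm{Sp}(2n,\R),\ n\ge1&\text{standard}&2n&n(n+1)/2\\
 \mathrm{SO}^*(2n),\ n\ge3&\text{standard}&2n&n(n-1)/2\\
 \mathrm{SU}(p,q),\ p+q\ge3&\text{standard}&p+q&pq\\
 \mathrm{SU}(n,1),\ n\ge4&\bigwedge^j,\ 2\le j\le n-1&\binom{n+1}{j}&n\\
 \mathrm{Spin}(n,2),\ n\ge5&\text{spin or half-spin}
      &2^{\lfloor(n+1)/2\rfloor}&n
\end{array}
\]

In the last two rows $s\ge n+2$, contrary to \eqref{eq:large}. For
$n=4$ in the fourth row and $n\le8$ in the fifth, this holds because
$R_\sigma$ is not symplectic and $N\ge n+2$. For the other values
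already $N/2\ge n+2$.

In the first row, \eqref{eq:large} gives $\mu\le(n+1)/2+1/n$. In the
second it gives $\mu\le(n-1)/2+1/n$, and also $n\ge5$ because
$s\ge2n$. In the third it gives $pq\ge\mu(p+q)-1$. This implies
$p,q\ge\mu$, and together with $pq\le N^2/4$ it implies $N\ge4\mu-1$.
In all cases either $\mu<N$ or $\mu=N=2$.

Suppose that $R_{\sigma'}$ is nontrivial for some $\sigma'\ne\sigma$.
We cannot have $\mu=N=2$, for then $R=\CC^2\otimes\CC^2$ would be an
orthogonal constituent of multiplicity one in a symplectic
representation. So $\dim R_{\sigma'}\le\mu<\dim R_\sigma$. In every
constituent, therefore, the tensor factor belonging to the noncompact
group is strictly the largest. By (a), some automorphism of $\CC$
carries $M_{\sigma'}$ to a noncompact factor. The corresponding
conjugate of $R$ is a constituent which violates this conclusion.
Hence $R=R_\sigma$.

The constituents are conjugate to one another and $V$ is faithful. So
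the factors $M_\sigma$ are conjugate over $\CC$ and all are
noncompact. Finally, $\mu$ is the degree of the division algebra $B$
over its center. In cases (i) and (ii), the adjoint involution of $B$
for $\psi$ is trivial on the center. A division algebra over a number
field with such an involution has degree at most two. In case (ii) the
multiplicity is even.
\end{proof}

\subsection{A rational plane}

Let $\mathbb H$ be the upper half-plane, and put
$E_\tau=\CC/(\mathbb Z+\tau\mathbb Z)$ for $\tau\in\mathbb H$. If
$e,f\in V$ are independent and $e-\tau f$ has type $(1,0)$, then $e,f$
span a Hodge substructure isomorphic to $H^1(E_\tau;\Q)$.

\begin{lemma}\label{lem:plane}
Let $V$ be irreducible and $\epsilon$-large, with $M$ nontrivial. One
of the following holds.
\begin{enumerate}
\item There are independent $e,f\in V$ such that, for every
$\tau\in\mathbb H$, the class $e-\tau f$ has type $(1,0)$ for some
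$J\in D$.
\item We have $\epsilon=1$ and $\dim V=4$, the algebra $B$ is an
indefinite quaternion algebra over $\Q$, and $\dim D=r(V_\R)=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $\mu=N=2$, and let $d$ be the number of factors
$M_\sigma$. Then $s(V_\R)=2d$ and $\dim D=d$. Largeness forces
$d=\epsilon=1$, which is (ii). We now exclude this case.

The $\psi$-adjoint $b\mapsto b^*$ is a positive involution of $B$,
because $B$ commutes with a compatible complex structure. Write
$\psi=\operatorname{Tr}_{B/\Q}\circ\phi$, where $\phi$ is a
skew-Hermitian form on the left $B$-space $V$ of dimension $N/\mu$. We
claim that $\phi(e,e)=0$ for some $e\ne0$.

In case (i) of Lemma~\ref{lem:group} with $\mu=1$, the form $\phi$ is
alternating and the claim is clear. Otherwise let $F$ be the fixed
field of $*$ in the center of $B$. It is totally real. The isotropic
$B$-lines are the $F$-points of a projective variety which is
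homogeneous under a connected semisimple group. Geometrically it is
the variety of isotropic planes in a constituent in cases (i) and
(ii), and of flags of dimensions $(\mu,N-\mu)$ in case (iii). By
Harder's theorem, such a variety has an $F$-point if it has a point
over every completion of $F$ \cite[Satz~4.3.3]{Harder}.

Real points exist by the list of groups in Lemma~\ref{lem:group},
using $p_\sigma,q_\sigma\ge\mu$ in case (iii). At a finite place we
use the classification of forms over local fields
\cite[Chs.~6 and~10]{Scharlau}.
\begin{itemize}
\item In case (i) the form corresponds to a symplectic space of
dimension at least four, or to a Hermitian space of rank at least two
over a quaternion division algebra. The first has isotropic planes and
the second has isotropic lines.
\item In case (ii) it corresponds to a quadratic space of dimension at
least ten, or to a skew-Hermitian space of rank at least five over a
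quaternion division algebra. The same conclusions hold.
\item In case (iii), if the place splits in the center of $B$, the
required flags exist because $N/\mu\ge2$. If it does not split, then
$B$ becomes a matrix algebra and we obtain a Hermitian space of
dimension $N$. Its Witt index is at least
$\lceil(N-2)/2\rceil\ge2\mu-1\ge\mu$.
\end{itemize}
This proves the claim.

Complete $e$ to a hyperbolic pair, so that $\phi(f,f)=0$ and
$\phi(e,f)=1$. Put $\Pi=\Q e\oplus\Q f$. On
$Be\oplus Bf=B\otimes\Pi$ we have
\[
 \psi(a\otimes u,b\otimes v)=\operatorname{Tr}_{B/\Q}(ab^*)\det(u,v).
\]
Given $\tau\in\mathbb H$, let $j$ be the complex structure on $\Pi_\R$
with $i$-eigenvector $e-\tau f$. Then $\det(u,ju)>0$ for $u\ne0$, so
$1\otimes j$ is compatible with $\psi$. On the real span of the
$\psi$-orthogonal complement of $B\otimes\Pi$, restrict the Hodge inner
product of any point of $D$, and write $\psi(u,v)=\langle Au,v\rangle$.
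The operator $A$ is skew and commutes with $B$. So $A(-A^2)^{-1/2}$ is
a compatible $B$-linear complex structure on the complement. Together
these give a compatible $B$-linear complex structure $J_1$ on $V_\R$
for which $e-\tau f$ has type $(1,0)$.

It remains to see that $J_1\in D$. Let $G$ be the identity component
of the centralizer of $B$ in $\mathrm{Sp}(V)$. Over $\CC$ it is a
product of groups $\mathrm{Sp}(R)$, $\mathrm{SO}(R)$ or
$\mathrm{GL}(R)$, one for each $\sigma$. By Lemma~\ref{lem:group} its
derived group is $M$. The real points of its center lie in $B_\R$ and
act trivially on $D$. Hence $G(\R)^+$ preserves $D$. For $J_0\in D$,
the operator $J_1J_0^{-1}$ is symplectic, commutes with $B$, and is
positive for the Hodge inner product of $J_0$. Its positive square
root lies in $G(\R)^+$ and conjugates $J_0$ to $J_1$.
\end{proof}

\section{Realization of periods}\label{sec:realization}

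\subsection{Translates of a subvariety of the period domain}

An \emph{algebraic subvariety} of $D$ is an irreducible analytic
component of the intersection of $D$ with a subvariety of its compact
dual. Let $u:D\to X=\Gamma\backslash D$ be the quotient map. We use
the following case of the Ax--Schanuel theorem.

\begin{theorem}[{\cite[Theorem~1.1]{MPT}}]\label{thm:as}
Let $D_0\subset D$ and $Z'\subset X$ be algebraic subvarieties. If a
component of $D_0\cap u^{-1}(Z')$ has dimension greater than
$\dim Z'-\operatorname{codim}D_0$, then its image lies in a proper
weakly special subvariety of $X$.
\end{theorem}

The next lemma is essentially due to Khelifa and Urbanik \cite{KU}.
See also \cite{ES} and \cite{GMST}. We include the short proof.

\begin{lemma}\label{lem:translate}
Suppose that $M$ is almost $\Q$-simple. Let $D_0\subset D$ be an
algebraic subvariety of codimension $c\le r(V_\R)$, and let
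$U\subset\widetilde Z$ be a nonempty open set. Then the set of
$\gamma\in M(\R)^+$ such that $J_z\in\gamma D_0$ for some $z\in U$ has
nonempty interior. In particular it meets $M(\Q)$.
\end{lemma}

\begin{proof}
Let $Z'$ be the Zariski closure of the image of $Z$ in $X$. It has
dimension $r=r(V_\R)$. There are countably many special subvarieties
of $X$. By (c) we can therefore choose $z\in U$ at which the period
map has rank $r$, and whose image is a smooth point of $Z'$ lying on
no proper special subvariety. Near $J_z$, the set $u^{-1}(Z')$ is an
$r$-dimensional manifold contained in the image of $U$.

Choose $\gamma_0\in M(\R)^+$ so that $J_z$ is a smooth point of
$\gamma_0D_0$. Since $M$ is almost $\Q$-simple, every proper weakly
special subvariety of positive dimension lies in a proper special
subvariety. By Theorem~\ref{thm:as}, the intersection
$\gamma_0D_0\cap u^{-1}(Z')$ therefore has dimension $r-c$ at $J_z$.
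Take a $c$-dimensional germ of submanifold of $u^{-1}(Z')$ which meets
$\gamma_0D_0$ only at $J_z$. The $c$ local equations of $\gamma_0D_0$
restrict to a holomorphic map from this germ to $\CC^c$ with an
isolated zero. Its local degree is positive, so a zero persists when$\gamma_0$ is replaced by any nearby $\gamma$. Finally, $M(\Q)$ is
dense in $M(\R)$ by real approximation \cite[Theorem~7.7]{PR}.
\end{proof}

For $\omega\in V_\CC$ and a symplectic plane $\Pi\subset V$, put
\[
 D_\omega=\{J\in D:J\omega=i\omega\},\qquad
 D_\Pi=\{J\in D:J\Pi_\R=\Pi_\R\}.
\]
Both sets are cut out by algebraic conditions on $V^{1,0}$. Recall
that $\dim V=2h$. The condition $\omega\in V^{1,0}$ is locally given
by $h$ holomorphic equations. The second condition defines a product
of Siegel spaces of genera $1$ and $h-1$, which is smooth of
codimension $h-1$ in the Siegel space of $V$. Thus, for every
component of these sets,
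\begin{equation}\label{eq:codim}
 \operatorname{codim}_DD_\omega\le h,\qquad
 \operatorname{codim}_DD_\Pi\le h-1 .
\end{equation}

\subsection{Compact families}

\begin{proof}[Proof of Theorem~\ref{thm:compact}]
Let $Z_0\subset\mathcal J_g$ be compact. Assume first that its general
point is the Jacobian of a smooth curve, and suppose that
$\dim Z_0\ge g$. Adding a level structure and resolving singularities,
we obtain a smooth projective variety $Z$, generically finite over
$Z_0$, with a variation as in Proposition~\ref{prop:large}. The
variation is defined on all of $Z$ because $Z_0$ is compact in
$\mathcal A_g$. By that proposition and Lemma~\ref{lem:group}, it has
an irreducible $0$-large summand $V$. Here $M$ is nontrivial, since
$r(V_\R)\ge h>0$.

Suppose that we are in case (i) of Lemma~\ref{lem:group} with $\mu=1$.
Then $M(\R)$ is the product of the symplectic groups of the real
components of $V$. Choose $\omega$ with $D_\omega\ne\emptyset$ and
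with nonzero projection to each complexified real component. By
Lemma~\ref{lem:translate} and \eqref{eq:codim}, we have
$\gamma\omega\in\Per(V)$ for $\gamma$ in a nonempty open subset of
$M(\R)$. The set $\Per(V)$ is also invariant under rescaling each
component by a positive number. By Witt's theorem, applied to the real
and imaginary parts of these projections, the orbit of $\omega$ under
$M(\R)$ and the rescalings is open in $V_\CC$. Hence $\Per(V)$ has
nonempty interior, contrary to Proposition~\ref{prop:current}.

In the remaining cases, take $e,f$ as in Lemma~\ref{lem:plane}(i). For
every $\tau\in\mathbb H$, Lemma~\ref{lem:translate} applied to a
component of $D_{e-\tau f}$ gives $\gamma\in M(\Q)$ with
$\gamma e-\tau\,\gamma f\in\Per(V)$. For a fixed $\gamma$, the set of
such $\tau$ has measure zero by Corollary~\ref{cor:plane}. This is a
contradiction, since $M(\Q)$ is countable. Thus $\dim Z_0\le g-1$.

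In general, a general point of $Z_0$ is a product of Jacobians of
smooth curves of genera $g_1,\dots,g_m$. The product map
$\prod\mathcal A_{g_j}\to\mathcal A_g$ is finite. So $Z_0$ is the
image of a compact subvariety of $\prod\mathcal J_{g_j}$ whose general
point is a tuple of Jacobians of smooth curves. Its $j$th projection
has dimension at most $g_j-1$, by the case just treated or, if
$g_j=1$, because $\mathcal A_1$ is affine. Hence $\dim Z_0\le g-m$.
Krichever's conjecture follows from the injectivity of the Torelli map
on $\mathcal M_g$.
\end{proof}

\subsection{Density of elliptic covers}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
We may replace $Z$ by a finite \'etale cover of a smooth dense Zariski
open subset which carries a family of curves. Fix a nonempty open set
$U\subset\widetilde Z$. A curve $C$ covers $E$ exactly when
$H^1(C;\Q)$ has a Hodge substructure isomorphic to $H^1(E;\Q)$.

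For (ii), write $E=E_\tau$. Proposition~\ref{prop:large} and
Lemma~\ref{lem:group} give an irreducible $0$-large summand $V$. Take
$e,f$ as in Lemma~\ref{lem:plane}(i). By Lemma~\ref{lem:translate} and
\eqref{eq:codim}, there are $z\in U$ and $\gamma\in M(\Q)$ with
$\gamma e-\tau\,\gamma f\in V_z^{1,0}$. Then $C_z$ covers $E$.

For (i), Proposition~\ref{prop:large} gives a $1$-large summand $V$.
If its monodromy is trivial, then $r(V_\R)=0$ and $\dim V=2$, so every
curve of the family covers an elliptic curve. Otherwise we may take
$V$ irreducible. In case (i) of Lemma~\ref{lem:plane}, put
$\Pi=\Q e\oplus\Q f$ and apply Lemma~\ref{lem:translate} to a
component of $D_\Pi$. We obtain $z\in U$ and $\gamma\in M(\Q)$ such
that the rational plane $\gamma\Pi$ is a Hodge substructure at $z$. In
case (ii), $\Gamma\backslash D$ is a Shimura curve and the image of
$U$ in $D$ is open. It therefore contains a point with complex
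multiplication by an imaginary quadratic field $K$. There the
endomorphism algebra of $V$ is $B\otimes K\cong\mathrm{Mat}_2(K)$, so
$V$ is a sum of two Hodge structures of rank two. In either case some
$C_z$ with $z\in U$ covers an elliptic curve.

Finally, a cover of genus $g$ of an elliptic curve has at most $2g-2$
branch points. After dividing by translations, we see that the covers
of a fixed $E$ lie in countably many subvarieties of $\mathcal M_g$ of
dimension at most $2g-3$. When $E$ varies, the bound becomes $2g-2$. A
very general complete intersection of dimension $g-1$ misses the first
collection, and one of dimension $g-2$ misses the second. So both
bounds are sharp.
\end{proof}

\end{document}
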